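\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{Definition}{Definition}[subsection]
\newtheorem{Question}[Definition]{Question}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Corollary}[Definition]{Corollary}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
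\newcommand{\fB}{\mathfrak{B}}
\newcommand{\Uo}{U^{\mathrm{opp}}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\wt}{wt}

\title{Eigenvarieties for $\mathrm{GSp}_{2g}$ on which the slopes are variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize
\paragraph{Abstract.} We construct $p$-adic families of Siegel eigenforms of any genus $g$ in which slopes, as well as weights, are analytic parameters. They have dimension up to $g+\lceil g/2\rceil$, whereas the usual eigenvariety has dimension $g$. Under a standard residual hypothesis, such a family passes through every classical eigenform of sufficiently ramified nebentypus. Its fibres are classical over the lattice points of an explicit cone, and we describe the ramification of the weight map there. The construction replaces analytic functions on polydiscs by Laurent series, and the compact operator $U_p$ by a Koszul complex. For definite unitary groups it lets all the slopes vary independently.
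}

\tableofcontents

\section{Introduction}

\subsection{Overview}
Like the eigencurve \cite{CM}, the eigenvarieties for $\GSp_{2g}$ constructed in \cite{Urban, AIP, Hansen, JN} come from the spectral theory of a compact operator. They are locally finite over a $g$-dimensional weight space, and the $U_p$-eigenvalues are analytic units on them. F.~Andreatta, A.~Iovita and V.~Pilloni asked whether the weight map is unramified at classical points \cite[Open Problem 1]{AIP}, and J.-F.~Wu \cite{Wu} built a pairing designed to detect its ramification.

Behind that question lies the wish to describe the eigenforms that are $p$-adically close to a given one. Even a positive answer describes only those of the same slope, because the valuation of a unit is locally constant. Yet the slopes in weight $\lambda$ can be as large as $\lambda$ itself. This leads to the following.

\begin{Question}\label{Q}
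Do eigenforms of different slopes lie in a common $p$-adic analytic family whose classical points can be located explicitly?
\end{Question}

For $g=1$, F.~Gouv\^ea and B.~Mazur \cite{GM} pass from one slope to another along the infinite fern, which consists of infinitely many separate families. R.~Coleman and W.~Stein \cite{CS} found convergent sequences of eigenforms of unbounded slope. A.~Conti \cite{Conti} showed, under residual hypotheses, that a family interpolating a Frobenius eigenvalue is either CM or a twist of a Hida or Coleman family. For ramified nebentypus, the slopes form arithmetic progressions \cite{BKi, WXZ, LWX}. This was extended to Hilbert modular forms at split primes in \cite{RZ}, and L.~Ye \cite{Ye} bounded the Newton polygons for unitary groups of higher rank.

We answer Question \ref{Q} positively in every genus, for sufficiently ramified nebentypus. Let $T$ be the diagonal torus of $G=\GSp_{2g}$ and let $\Delta=\{\beta_1,\dots,\beta_g\}$ be the set of simple roots, with $\beta_g$ long. A weight $\lambda\in\Z^g$ has coordinates $k_\beta=\pr{\lambda}{\beta^\vee}$. We make the following choices.
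\begin{itemize}
\item A smooth character $\chi$ of $T(\Z_p)$ which is \emph{deep}: $\chi\circ\beta^\vee$ has conductor at least $p^8$ for every root $\beta$.
\item A maximal ideal $\fm$ of the tame Hecke algebra $\TT$ satisfying the following condition.
\begin{itemize}
\item[(H)] At every $p$-power level, after localisation at $\fm$, the mod $p$ homology of the Siegel variety is concentrated in the middle degree and that of its Borel--Serre boundary vanishes.
\end{itemize}
If $p>2g$ and $\fm$ is generic at some odd prime not dividing the level or $p$, the first half of (H) follows from the second by \cite{YZ}.
\item A subset $I\subset\Delta$ whose connected components $I_1,\dots,I_s$ are all of type $A$, and an end $\alpha_b$ of each $I_b$. Put $I^0=I\smallsetminus\{\alpha_1,\dots,\alpha_s\}$. Let $\Gamma$ be the set of positive roots in the span of $I$ that involve some $\alpha_b$. It is a basis of $\Z I$.
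\end{itemize}
An \emph{eigensystem} is a pair $(\theta,a)$, where $\theta$ is a character of $\TT$ and $a$ records the eigenvalues of the $U_p$-operators. We regard $a$ as a character of the lattice $Y$ spanned by the fundamental coweights $w_\beta$. Its \emph{slope} is the vector $h\in\Q\Delta$ with $\pr{h}{y}=v_p(a(y))$. For $u=\sum_{\gamma\in\Gamma}u_\gamma\gamma\in\Z\Gamma$, we write $p^ua$ for the character $y\mapsto p^{\pr{u}{y}}a(y)$, of slope $h+u$.

\begin{Theorem}\label{main}
Let $g\geq1$, let $p$ be an odd prime, and choose $\chi$, $\fm$, $I$ as above. Let $x$ be any classical eigensystem of weight $\lambda_0$ and nebentypus $\chi$ belonging to $\fm$, and let $h$ be its slope. Then there exist
\begin{itemize}
\item a polydisc $\cU$ of dimension $g+s$ centred at $(\lambda_0,0)$, with coordinates $k_\beta$ $(\beta\notin I^0)$ and $u_\gamma$ $(\gamma\in\Gamma)$,
\item a reduced affinoid $\cV$ and a finite map $\wt:\cV\to\cU$ which is surjective on every irreducible component,
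\item homomorphisms $\theta:\TT\to\sO(\cV)$ and $a:Y\to\sO(\cV)^\times$, and a constant $C$,
\end{itemize}
with the following properties.
\begin{enumerate}
\item There is exactly one point above $(\lambda_0,0)$, and its eigensystem is $x$.
\item Let $x'\in\cV$ lie above $(\lambda,u)$, where $u\in(p-1)\Z\Gamma$ and $u_\gamma\geq C$ for all $\gamma$. Then $(\theta_{x'},p^ua_{x'})$ is an overconvergent eigensystem of weight $\lambda$ and slope $h+u$.
\item Suppose moreover that $\lambda\in\lambda_0+(p-1)\Z^g$ and $k_\beta-\pr{u}{w_\beta}\geq C$ for all $\beta\notin I^0$. Then this eigensystem is classical, of the same level and nebentypus as $x$. Such points are Zariski dense in $\cV$.
\item The map $\wt$ is \'etale outside a hypersurface of $\cU$. It is unramified at a point as in (3) if and only if the classical multiplicity is constant on the nearby points as in (3).
\end{enumerate}
(See Theorem \ref{local}, Theorem \ref{control} and Proposition \ref{ram}.)
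\end{Theorem}

For $I=\{\beta_g,\beta_{g-2},\dots\}$, all $g$ weights and $\lceil g/2\rceil$ slopes vary independently. For $I=\{\beta_1,\dots,\beta_{g-1}\}$ and $\alpha_1=\beta_1$, the weight is $\lambda_0+(k+j,k,\dots,k)$ and $g-1$ slopes vary independently. In particular, $x$ lies in one-parameter families of classical eigenforms whose slopes grow linearly with the weight (Corollary \ref{cor}). For definite unitary groups no residual hypothesis is needed, and one may take $I=\Delta$, so that all the slopes vary (Corollary \ref{unitary}).

\subsection{Some remarks}
We first describe the method and its debts.
\begin{enumerate}
\item Overconvergent homology has as coefficients the analytic functions on a polydisc in the flag variety. We replace the discs in the directions $\Gamma$ by annuli and multiply by the formal monomial $\prod z_\gamma^{u_\gamma}$. This is an analytic counterpart of O.~Mathieu's twisted localisation of highest weight modules \cite{Mathieu}.
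\item The $U_p$-operators move the annuli, so they are not endomorphisms of any one of these spaces. For deep $\chi$, however, A.~Roche's description of the Hecke algebra \cite{Roche} provides operators that move the annuli back. We show that this makes their Koszul complex perfect. For $g=1$ the relevant identity is the Atkin--Lehner relation, which also drives \cite{WXZ,LWX}. Koszul complexes in the $U_p$-operators were used for locally analytic principal series in \cite{KS}.
\item The proof uses no estimate for Newton polygons, no halo decomposition and no Galois representations.
\end{enumerate}
The theorem has the following limits.
\begin{enumerate}
\setcounter{enumi}{3}
\item The exponent $8$ has not been optimised, but the method says nothing about trivial nebentypus.
\item Part (4) is a criterion. We do not settle \cite[Open Problem 1]{AIP}.
\item Our eigenvariety is constructed over a unit polydisc of weights, but we prove that it is finite over the weights only locally near points with integral $u$.
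\end{enumerate}

\paragraph{Outline of the paper.} Section 2 introduces the level at $p$ and the modules of Laurent functions. Section 3 proves the finiteness theorem and constructs the eigenvariety. Section 4 contains the control theorem, the study of ramification and the corollaries.

\paragraph{Notations and conventions.}
\begin{itemize}
\item $L/\Q_p$ is a finite extension containing the values of $\chi$, with ring of integers $\cO$. We enlarge it to make any point under discussion rational.
\item The tame level is $\Gamma(N)$ with $N\geq3$ prime to $p$, and $\TT$ is the spherical Hecke algebra over $\cO$ outside $Np$.
\item $B\supset T$ is the upper triangular Borel subgroup, $\Uo$ is the unipotent radical of the opposite Borel, $\Phi^+$ is the set of positive roots, and $\rho$ is their half sum. As in \cite{Wu}, a weight $(k_1,\dots,k_g)$ is the character $\tau\mapsto\prod_{i\leq g}\tau_i^{k_i}$ of $T$.
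\item For dominant $\lambda$, $V_\lambda$ is the space of regular functions on $G$ with $F(xb)=\lambda(b)F(x)$ for $b\in B$. Left translation makes it a right $G$-module.
\item Analytic spaces are rigid spaces over $L$. A map of Banach modules is \emph{compact} if it is a uniform limit of maps with finitely generated image.
\end{itemize}

\section{Laurent functions}

\subsection{Algebraic and \texorpdfstring{$p$}{p}-adic groups}
Let $p^{c_\beta}$ be the conductor of $\chi\circ\beta^\vee$. Following \cite{Roche}, let $J$ be the group generated by $T(\Z_p)$ and the root subgroups
\[
U_\beta(p^{\lfloor c_\beta/2\rfloor}\Z_p),\qquad U_{-\beta}(p^{\lceil c_\beta/2\rceil}\Z_p)\qquad(\beta\in\Phi^+).
\]
It has an Iwahori factorisation with respect to every Borel containing $T$, and $\chi$ extends to a character of $J$ which is trivial on the root subgroups. Since $\chi$ is deep,
\begin{equation}\label{J}
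\text{every element of $J$ is congruent modulo $p^4$ to an element of $T(\Z_p)$.}
\end{equation}

Choose cocharacters $w_\beta$ of $T$ dual to $\Delta$, and let $Y$ be their span. For $y\in Y$ put
\[
t_y=y(p)^{-1},\qquad J_y=J\cap t_yJt_y^{-1},\qquad d(y)=\sum_{\beta\in\Phi^+}\max(0,-\pr{\beta}{y}).
\]
One may take the $t_{w_\beta}$ to be the matrices $\mathbf{u}_{p,i}$ of \cite{Wu}. For a left $L[G(\Q_p)]$-module $\Pi$, not necessarily smooth, define an operator on $\chi\otimes_{L[J]}\Pi$ by
\[
U_y(1\otimes v)=p^{-d(y)}\sum_{j\in J/J_y}\chi(j)\otimes t_y^{-1}j^{-1}v .
\]

\begin{Lemma}\label{roche}
We have $U_yU_{y'}=U_{y+y'}$ for all $y,y'\in Y$, dominant or not.
\end{Lemma}
\begin{proof}
It suffices to treat $\Pi=L[G(\Q_p)]$. The claim is then an identity in the Hecke algebra of $(J,\chi)$, and we may extend scalars to $\C$.

View $\chi$ as a homomorphism from $\Z_p^\times$ to the dual torus. Its image is cyclic, and no root of the dual group is trivial on a generator. The derived group of the dual group is simply connected, so the centraliser of this generator is connected, by Steinberg's theorem. Thus $\chi$ has trivial stabiliser in the Weyl group.

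By \cite{Roche}, the pair $(J,\chi)$ is a cover of $(T(\Z_p),\chi)$ in the sense of \cite{BKu}, and when the stabiliser is trivial its Hecke algebra is isomorphic to $\C[T(\Q_p)/T(\Z_p)]$. So we may check the identity on the simple modules. These are the lines $\chi\otimes_J\pi$, where $\pi$ is the normalised principal series of a character $\psi$ of $T(\Q_p)$ extending $\chi$.

For every Borel containing $T$, the cover property identifies this line with the $\chi$-isotypic part of the normalised Jacquet module of $\pi$. The torus acts on that part by $\psi$, since no other Weyl conjugate of $\psi$ extends $\chi$. Given $y$, choose a Borel whose unipotent radical is contracted by $t_y^{-1}$. The usual computation in the Jacquet module shows that $p^{d(y)}U_y$ acts by $[J:J_y]^{1/2}\psi(t_y)^{-1}$. As
\[
[J:J_y]=p^{\sum_{\beta\in\Phi^+}|\pr{\beta}{y}|}=p^{2\pr{\rho}{y}+2d(y)},
\]
the operator $U_y$ acts by $p^{\pr{\rho}{y}}\psi(t_y)^{-1}$. This is multiplicative in $y$.
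\end{proof}

Put $\Delta'=\Delta\smallsetminus I$. We have $\Phi^+=\Phi'\sqcup\Gamma\sqcup\Phi^0$, where $\Phi'$ consists of the roots involving an element of $\Delta'$, and $\Phi^0$ of those in the span of $I^0$. Define
\[
Y^+=\{y\in Y:\pr{\beta}{y}\geq0\text{ for all }\beta\in\Phi'\},\qquad
\sigma(y)=(\pr{\gamma}{y})_{\gamma\in\Gamma},\qquad
\eta=\sum_{\beta\in\Delta'}w_\beta .
\]
The element $\eta$ pairs positively with $\Phi'$ and trivially with $\Gamma\cup\Phi^0$. The set $\Gamma\cup\Delta'$ is a basis of the root lattice. Adding multiples of $\eta$ to the dual basis, we find $y_\gamma\in Y^+$ such that $\sigma(y_\gamma)$ is the standard vector $e_\gamma$. Fix $c\geq0$ such that all the elements
\[
y'_\gamma=c\eta-y_\gamma
\]
lie in $Y^+$. Then $\sigma(y'_\gamma)=-e_\gamma$, and
\[
\fB=\{y_\gamma:\gamma\in\Gamma\}\cup\{w_\beta:\beta\in\Delta'\}
\]
is a basis of $Y$.

\subsection{Laurent functions}
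Fix a dominant weight $\lambda_0$. Let $\cW$ be the closed unit polydisc with coordinates $k_\beta$ $(\beta\notin I^0)$ and $u_\gamma$ $(\gamma\in\Gamma)$. It has dimension $g+s$. We write its points as $(\lambda,u)$, where $k_\beta=\pr{\lambda_0}{\beta^\vee}$ for $\beta\in I^0$. We call $\lambda$ \emph{integral} if it lies in $\lambda_0+(p-1)\Z^g$, and $u$ \emph{integral} if it lies in $(p-1)\Z\Gamma$.

If $z$ is congruent modulo $p$ to an element of $\Z_p^\times$ and $|r|\leq1$, put $z^r=\exp(r\log z)$. With this convention, put $\lambda(\tau)=\lambda_0(\tau)\prod_i\tau_i^{(\lambda-\lambda_0)_i}$. At integral points these are the usual algebraic characters.

Write $\Uo$ as the product of its root subgroups, taking first those indexed by $\Phi'$, then $\Gamma$, then $\Phi^0$. This gives coordinates $z_\beta$ $(\beta\in\Phi^+)$ on $\Uo$ over $\Z_p$. We give $z_\beta$ the degree $\beta$. A \emph{box} is a product $Q=\prod_{\gamma\in\Gamma}Q_\gamma$ of closed intervals $Q_\gamma\subset[0,3]$ with integer endpoints. It defines the affinoid
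\[
\bD_Q=\{\xi\in\Uo:\ |z_\beta(\xi)|\leq1\text{ for all }\beta,\quad v_p(z_\gamma(\xi))\in Q_\gamma\text{ for }\gamma\in\Gamma\}.
\]

Let $j\in J$ be congruent to $\tau\in T(\Z_p)$ modulo $p^4$, as in \eqref{J}, and let $\xi\in\bD_Q$. Then $j\xi=(j*\xi)\,b(j,\xi)$ with $j*\xi\in\Uo$ and $b(j,\xi)\in B$, and
\begin{equation}\label{cong}
j*\xi\equiv\tau\xi\tau^{-1},\qquad b(j,\xi)\equiv\tau\pmod{p^4}.
\end{equation}
Hence $J$ preserves $\bD_Q$, and $z_\gamma(j*\xi)/z_\gamma(\xi)$ is congruent modulo $p$ to an element of $\Z_p^\times$. So
\begin{equation}\label{action}
(F|j)(\xi)=\lambda(b(j,\xi))\prod_{\gamma\in\Gamma}\left(\frac{z_\gamma(j*\xi)}{z_\gamma(\xi)}\right)^{u_\gamma}F(j*\xi)
\end{equation}
defines a continuous isometric right action of $J$ on $\sO(\cW\times\bD_Q)$. At an integral point it is left translation on the function
\begin{equation}\label{tilde}
\widetilde F(\xi b)=z^u(\xi)F(\xi)\lambda(b),\qquad z^u=\prod_\gamma z_\gamma^{u_\gamma}.
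\end{equation}

For $\beta\in\Delta$, let $\Theta_\beta$ be the derivative along right translation by $U_{-\beta}$. It commutes with left translation and lowers degrees by $\beta$. We use two standard facts from the Bernstein--Gelfand--Gelfand resolution \cite{BGG}.
\begin{itemize}
\item If $k_\beta\geq0$ and $\widetilde F$ transforms under $B$ by $\lambda$, then $\Theta_\beta^{k_\beta+1}\widetilde F$ transforms by $\lambda-(k_\beta+1)\beta$.
\item For dominant $\lambda$, restriction to $\Uo$ identifies $V_\lambda$ with the polynomials killed by $\Theta_\beta^{k_\beta+1}$ for all $\beta\in\Delta$.
\end{itemize}

\begin{Definition}
The module of \textbf{Laurent functions} on the box $Q$ is
\[
\bR(Q)=\{F\in\sO(\cW\times\bD_Q):\Theta_\beta^{k_\beta+1}F=0\text{ for all }\beta\in I^0\}.
\]
For an affinoid $\sO(\cW)$-algebra $S$, we put $\bR_S(Q)=\bR(Q)\widehat\otimes_{\sO(\cW)}S$.
\end{Definition}

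For $\beta\in I^0$, the operator $\Theta_\beta$ involves only the variables indexed by $\Phi^0$. By the first fact and \eqref{tilde}, its defining conditions are preserved by $J$ at every integral point. Integral points are Zariski dense in $\cW$, so $\bR(Q)$ is $J$-stable. By the second fact, applied to the Levi subgroup attached to $I^0$, the conditions cut out a fixed finite-dimensional graded space $W$ of polynomials in those variables. Thus $\bR(Q)$ has an orthogonal basis over $\sO(\cW)$ consisting of the homogeneous elements
\begin{equation}\label{basis}
f\cdot\prod_{\beta\in\Phi'}z_\beta^{n_\beta}\prod_{\gamma\in\Gamma}z_\gamma^{n_\gamma}\qquad(n_\beta\geq0,\ n_\gamma\in\Z),
\end{equation}
where $f$ runs through a homogeneous orthonormal basis of $W$.

For $y\in Y^+$ and boxes with $Q+\sigma(y)\subset Q'$, the formula
\[
(F|t_y)(\xi)=F(t_y\xi t_y^{-1})
\]
defines a continuous map $\bR(Q')\to\bR(Q)$. It multiplies an element of degree $\nu$ by $p^{\pr{\nu}{y}}$. For $y=0$ it is the restriction map $\res$.

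\begin{Lemma}\label{dense}
At an integral point $(\lambda,u)$, the rational functions in $\bR(Q)$ form a dense subspace, and these subspaces are preserved by $J$ and the $t_y$. Under \eqref{tilde}, the map $F\mapsto F|t_y$ becomes $\lambda(t_y)^{-1}p^{-\pr{u}{y}}$ times left translation by $t_y$. Consequently, over all of $\cW$,
\[
(F|j)|t_y=(F|t_y)|t_y^{-1}jt_y\qquad(j\in J_y).
\]
\end{Lemma}
\begin{proof}
The basis \eqref{basis} consists of rational functions, and \eqref{action} is a rational formula at an integral point. The second assertion follows from $t_y\xi=(t_y\xi t_y^{-1})t_y$. The identity therefore holds for rational functions at integral points. It extends by continuity and Zariski density.
\end{proof}

\section{The homology with Laurent coefficients and the eigenvariety}

\subsection{Hecke operators}
Let $X_{K_p}$ be the complex Siegel variety of level $\Gamma(N)K_p$, let $q=g(g+1)/2$, and put
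\[
M=\varprojlim_{K_p}H_q(X_{K_p},\cO)_\fm .
\]
It carries commuting actions of $\TT$ and $G(\Q_p)$. By (H), the minimal complex computing completed homology over the pro-$p$ Sylow subgroup of $J$ has a single term. So $M$ is a finite projective $\cO[[J]]$-module; see for instance \cite{GN}. For a Banach module $V$ with a continuous isometric right $J$-action, put
\[
E(V)=(V\otimes\chi)\otimes_{\cO[[J]]}M .
\]
The functor $E$ is exact, and $E(V)$ is a direct summand of a finite power of $V$. We norm it by taking as unit ball the image of (unit ball of $V$)$\,\otimes\,M$.

For dominant $\lambda$ we have $E(V_\lambda)=H_q(X_J,V_\lambda\otimes\chi)_\fm$. By (H) this is interior homology, so it is a direct sum of contributions of discrete automorphic representations.

For $y\in Y^+$ and $Q+\sigma(y)\subset Q'$, define $U_y:E(\bR_S(Q'))\to E(\bR_S(Q))$ by
\begin{equation}\label{U}
U_y(F\otimes m)=p^{-d(y)}\sum_{j\in J/J_y}\chi(j)\,(F|j|t_y)\otimes t_y^{-1}j^{-1}m .
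\end{equation}
By Lemma \ref{dense}, the sum does not depend on the representatives and is $J$-balanced. By continuity it is $\cO[[J]]$-balanced. The operator $U_y$ commutes with $\TT$.

The same formula applies to subquotients stable under $J$ and $t_y$. Evaluating it on generators of $M$ shows that
\begin{equation}\label{norm}
\|U_y\|\leq p^{d(y)}\|t_y\|,\qquad\text{and $U_y$ is compact if $t_y$ is.}
\end{equation}

On $E(V_\lambda)$, formula \eqref{U} makes sense for all $y\in Y$, and the $U_{w_\beta}$ are the usual integrally normalised $U_p$-operators. A \emph{classical eigensystem} of weight $\lambda$ and nebentypus $\chi$ is a system of eigenvalues $(\theta,a)$ of $\TT$ and the $U_y$ on $E(V_\lambda)$. Its \emph{multiplicity} is the dimension of its eigenspace. These operators act semisimply, because the local spaces $\chi\otimes_J\pi$ in the proof of Lemma \ref{roche} are lines.

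\begin{Proposition}\label{mult}
On the modules $E(\bR_S(Q))$, we have $U_yU_{y'}=U_{y+y'}$ for $y,y'\in Y^+$ whenever the left side is defined.
\end{Proposition}
\begin{proof}
Replace $M$ in \eqref{U} by $L[G(\Q_p)]$ and take $m=1$. Both sides are induced by the resulting maps from some $\bR(Q')$ to
\[
(\bR(Q)\otimes\chi)\otimes_{L[J]}L[G(\Q_p)]=\bigoplus_{J\backslash G(\Q_p)}\bR(Q).
\]
Each of these maps has finitely many non-zero components, all continuous and $\sO(\cW)$-linear. So it suffices to compare them at an integral point and on rational functions.

By \eqref{tilde}, these embed in the function field $L(G)$, on which all of $G(\Q_p)$ acts. By Lemma \ref{dense}, the operator \eqref{U} is then $\lambda(t_y)^{-1}p^{-\pr{u}{y}}$ times the operator of Lemma \ref{roche} for $\Pi=L(G)\otimes L[G(\Q_p)]$. The scalar is multiplicative in $y$, so that lemma gives the result.
\end{proof}

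\subsection{A finiteness theorem}
Let $\widehat Y=\Hom(Y,\mathbb{G}_m)$, a rigid torus of dimension $g$, with universal character $a$. Let $\Sp S$ be an affinoid mapping to $\cW\times\widehat Y$, and let $Q\subset[0,2]^\Gamma$ be a box. For $\Sigma\subset\fB$, let $Q_\Sigma$ be the box obtained by increasing the right endpoint of $Q_\gamma$ by $1$ for each $y_\gamma\in\Sigma$. Define
\[
\cK_i(Q)=\bigoplus_{\Sigma\subset\fB,\ |\Sigma|=i}E(\bR_S(Q_\Sigma))\qquad(0\leq i\leq g).
\]
The differential from the summand $\Sigma$ to the summand $\Sigma\smallsetminus\{y\}$ is $\pm(U_y-a(y)\res)$, with the Koszul signs. By Proposition \ref{mult} this is a complex, and $\TT$ acts on it. We write
\[
\cK=\cK_S=\cK_\bullet([1,1]^\Gamma).
\]

\begin{Lemma}\label{shrink}
The restriction map $\cK_\bullet([0,2]^\Gamma)\to\cK$ is a quasi-isomorphism.
\end{Lemma}
\begin{proof}
We shrink the interval of one root $\gamma$ at a time. Filtering by the subsets of the other $y_{\gamma'}$, we may fix the intervals of all $\gamma'\neq\gamma$ and discard their differentials.

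Let $P[l,r]$ be the Koszul complex of the operators $U_{w_\beta}-a(w_\beta)$, $\beta\in\Delta'$, on the module whose $\gamma$-interval is $[l,r]$. On this complex, $U_{c\eta}$ is homotopic to the unit $a(c\eta)$. By Proposition \ref{mult}, both composites of $U_{y_\gamma}$ and $U_{y'_\gamma}$ equal $U_{c\eta}$. Hence
\begin{equation}\label{shift}
U_{y_\gamma}:P[l+1,r+1]\to P[l,r]\quad\text{is a quasi-isomorphism.}
\end{equation}

Restriction maps are injective. If two closed intervals meet, a Laurent series on their intersection is the sum of one on each interval, and a series converging on both converges on their union. As $E$ is exact, restriction therefore induces isomorphisms
\begin{equation}\label{MV}
P[1,3]/P[0,3]\simeq P[1,2]/P[0,2],\qquad P[1,2]/P[1,3]\simeq P[2,2]/P[2,3].
\end{equation}

Let $Z[l,r]$ be the cone of $U_{y_\gamma}-a(y_\gamma)\res:P[l,r+1]\to P[l,r]$. We must show that the inclusions $Z[0,2]\subset Z[1,2]\subset Z[1,1]$ have acyclic quotients.

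The first quotient is the cone of the induced map
\[
P[1,3]/P[0,3]\to P[1,2]/P[0,2].
\]
Here $U_{y_\gamma}$ induces zero, since it sends $P[1,3]$ into $P[0,2]$. The map $a(y_\gamma)\res$ is an isomorphism by \eqref{MV}.

The second quotient is the cone of the induced map
\[
P[1,2]/P[1,3]\to P[1,1]/P[1,2].
\]
Here $\res$ induces zero. The map $U_{y_\gamma}$ is the second isomorphism of \eqref{MV} followed by $P[2,2]/P[2,3]\to P[1,1]/P[1,2]$, which is a quasi-isomorphism by \eqref{shift}.
\end{proof}

\begin{Theorem}\label{finite}
The complex $\cK_S$ is perfect over $S$, of Tor-amplitude in $[0,g]$. Its formation commutes with affinoid base change.
\end{Theorem}
\begin{proof}
Consider $\res\circ U_\eta:\cK_\bullet([0,2]^\Gamma)\to\cK$. It is a quasi-isomorphism by Lemma \ref{shrink}, since $U_\eta$ is homotopic to a unit. In each summand, restriction shrinks every interval by $1$ at both ends, and $t_\eta$ multiplies every $z_\beta$ with $\beta\in\Phi'$ by a positive power of $p$. So $\res\circ\,t_\eta$ is diagonal in the orthonormal bases obtained by scaling \eqref{basis}, with entries tending to zero. By \eqref{norm}, our quasi-isomorphism is compact in every degree.

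Kiehl's lemma states that if a quasi-isomorphism between complexes of Banach modules over an affinoid algebra is compact in every degree, then the homology modules are finite (\cite[\S2]{Kiehl}; see also \cite[\S1]{KL}). So $\cK_S$ has finite homology. Its terms are flat, being direct summands of Banach modules isomorphic to $S\langle X\rangle$. This proves the first assertion.

For $S\to S'$, both $\cK_S\otimes_SS'$ and $\cK_{S'}$ are bounded complexes of flat modules with finite homology. The natural map between them is an isomorphism modulo each maximal ideal of $S'$. By Nakayama's lemma it is a quasi-isomorphism.
\end{proof}

\subsection{The Laurent eigenvariety}
By Theorem \ref{finite}, the modules $H_0(\cK_S)$ define a coherent sheaf $\sM$ on $\cW\times\widehat Y$ with an action of $\TT$.

\begin{Definition}
The \textbf{Laurent eigenvariety} $\cE_I$ is the relative spectrum of the coherent subalgebra of $\End(\sM)$ generated by $\TT$ over $\sO_{\cW\times\widehat Y}$. We write $\wt:\cE_I\to\cW$ for the projection.
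\end{Definition}

We study the fibre of $\cK$ over a point $(\lambda,u)$ with $u$ integral and $\lambda$ arbitrary. Multiplication by $z^u$ is a $J$-equivariant isomorphism from the specialisation of $\bR(Q)$ at $(\lambda,u)$ to its specialisation at $(\lambda,0)$. It carries $p^{\pr{u}{y}}t_y$ to $t_y$. After rescaling the summands, we obtain a $\TT$-equivariant isomorphism
\begin{equation}\label{translate}
\cK\text{ at }(\lambda,u,a)\ \simeq\ \cK\text{ at }(\lambda,0,p^ua),
\end{equation}
where $a$ may vary in an affinoid of $\widehat Y$.

Now specialise at $(\lambda,0)$. The series with $n_\gamma\geq0$ are those which extend to the domain where $Q_\gamma$ is replaced by $[\min Q_\gamma,\infty]$. That domain is $J$-stable by \eqref{cong}, and the product over $\Gamma$ in \eqref{action} is now trivial. So these series form a closed subspace stable under $J$ and the $t_y$.

Using these subspaces for each $\gamma$ in turn, we get a finite filtration of $\bR(Q)$. Its graded pieces $\bR^\epsilon(Q)$ are indexed by $\epsilon\in\{\pm\}^\Gamma$. The piece $\bR^\epsilon(Q)$ has as orthogonal basis the elements \eqref{basis} with $n_\gamma\geq0$ if $\epsilon_\gamma=+$, and $n_\gamma<0$ if $\epsilon_\gamma=-$. It depends only on the left endpoint of $Q_\gamma$ in the first case, and only on the right endpoint in the second. Let $\cK^\epsilon$ be the corresponding graded piece of $\cK$.

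When all signs are $+$ we obtain a submodule, which we denote by
\[
\bA_\lambda=\bR^{+}([1,1]^\Gamma).
\]
This is the usual analytic induction on a polydisc, from the parabolic attached to $I^0$; compare \cite{Hansen} for $I^0=\emptyset$, and \cite{Loeffler} in general. An \emph{overconvergent eigensystem} of weight $\lambda$ is a system of eigenvalues on $E(\bA_\lambda)$ in which the $U_y$, $y\in\fB$, have non-zero eigenvalues. If $\lambda$ is integral and dominant, then $V_\lambda\subset\bA_\lambda$. So classical eigensystems are overconvergent.

Let $\fB_\epsilon$ be obtained from $\fB$ by replacing $y_\gamma$ with $y'_\gamma$ whenever $\epsilon_\gamma=-$. It is again a basis of $Y$.

\begin{Lemma}\label{pieces}
For $y\in\fB_\epsilon$, the operators $U_y$ define commuting endomorphisms of the $L$-Banach spaces $E(\bR^\epsilon(Q_\Sigma))$, where $Q=[1,1]^\Gamma$. They commute with the maps $\res$ and $U_{y'}$, $y'\in\fB$, which make up the differential. Moreover:
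\begin{enumerate}
\item On $\cK^\epsilon$, the endomorphism $U_y$ is homotopic to $a(y)$.
\item The norm of $U_y$ is bounded independently of $\lambda$.
\item The product $\prod_{y\in\fB_\epsilon}U_y$ is compact.
\end{enumerate}
\end{Lemma}
\begin{proof}
For $y=w_\beta$ there is nothing to construct, and (1) is the usual Koszul homotopy. Fix $\gamma$, and let $E_1$ and $E_0$ be the spaces with $\gamma$-interval $[1,2]$ and $[1,1]$, the other intervals being the same. If $\epsilon_\gamma=+$, then $\res:E_1\to E_0$ is an isomorphism, and the same remark applies to $U_{y_\gamma}$.

If $\epsilon_\gamma=-$, then $E_1$ is also the space with interval $[2,2]$. So $y'_\gamma$ gives a map $\kappa:E_0\to E_1$. The required endomorphism is $\kappa\circ\res$ on $E_1$ and $\res\circ\,\kappa$ on $E_0$. By Proposition \ref{mult}, both composites of $\kappa$ with $U_{y_\gamma}:E_1\to E_0$ equal $U_{c\eta}$, and $\kappa$ commutes with the operators in the other directions. This gives the commutation relations. It also shows that $\kappa$ is a null-homotopy of $U_{c\eta}-a(y_\gamma)U_{y'_\gamma}$. Since $U_{c\eta}$ is homotopic to $a(c\eta)$, we obtain (1).

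For $y\in\fB_\epsilon$, each factor $z_\beta^{n_\beta}$ or $z_\gamma^{n_\gamma}$ of a basis element of $\bR^\epsilon$ has degree pairing non-negatively with $y$. The factor $f$ lies in the fixed space $W$. So (2) follows from \eqref{norm}.

Finally, the product in (3) is $U_{y_\epsilon}$, where $y_\epsilon$ is the sum of the elements of $\fB_\epsilon$. The map $t_{y_\epsilon}$ multiplies the element \eqref{basis} by $p^e$ with $e\geq\sum n_\beta+\sum|n_\gamma|-O(1)$. It is therefore compact.
\end{proof}

For an affinoid open $\cY\subset\widehat Y$, let $E(\bA_\lambda)[\cY]$ be the sum of the generalised eigenspaces of the $U_y$ whose eigenvalues lie in $\cY$. We use the same notation for $V_\lambda$.

\begin{Proposition}\label{fibres}
If $u$ is integral, the homology of $\cK$ over $\{(\lambda,u)\}\times\cY$ has finite support. Over $\{(\lambda,0)\}\times\cY$, the complex $\cK^+$ is a resolution of $E(\bA_\lambda)[\cY]$.
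\end{Proposition}
\begin{proof}
By \eqref{translate} we may take $u=0$, and we may treat each $\cK^\epsilon$ separately. Apply Riesz theory to the compact operator $U_{y_\epsilon}$. It splits each space in Lemma \ref{pieces} into a finite-dimensional part on which $U_{y_\epsilon}$ is invertible, and a part on which its spectral radius is less than $\min_\cY|a(y_\epsilon)|$. With the same cut-off on each space, the splitting is respected by all the operators, so it splits $\cK^\epsilon$.

On the second summand, $U_{y_\epsilon}-a(y_\epsilon)$ is invertible and acts as zero on homology. So this summand is acyclic. On the first summand, each $U_y$ with $y\in\fB_\epsilon$ is killed by a non-zero polynomial over $L$. The same polynomial in $a(y)$ kills the homology. Since the $a(y)$ are coordinates on $\widehat Y$, the support is finite.

When all signs are $+$, the first summand is the ordinary Koszul resolution of a finite-dimensional $L[Y]$-module, tensored with $\sO(\cY)$. This gives the last assertion.
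\end{proof}

\begin{Theorem}\label{local}
Every overconvergent eigensystem $(\theta_x,a_x)$ of weight $\lambda$ defines a point $x\in\cE_I$ above $(\lambda,0)$. There are polydiscs $\cU\ni(\lambda,0)$ and $\cY\ni a_x$, and an open and closed subspace $\cV\ni x$ of the preimage of $\cU\times\cY$ in $\cE_I$, such that:
\begin{enumerate}
\item the slope is constant on $\cY$, and $\cK$ is a resolution of $\sM$ over $\cU\times\cY$;
\item $\sM(\cU\times\cY)$ and $\sM(\cV)$ are finite free $\sO(\cU)$-modules;
\item $\cV\to\cU$ is finite and surjective on every irreducible component, and $x$ is the only point above $(\lambda,0)$.
\end{enumerate}
\end{Theorem}
\begin{proof}
Let $R$ be the local ring of $\cW\times\widehat Y$ at $z=(\lambda,0,a_x)$, and let $R_0$ be that of $\cW$ at $(\lambda,0)$. By Theorem \ref{finite}, the stalk $\cK_z$ is quasi-isomorphic to a complex of finite free $R$-modules in degrees $0,\dots,g$.

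Reduce this complex modulo the maximal ideal of $R_0$. We get a complex of length at most $g$ over a regular local ring of dimension $g$. Its homology has finite length, by Proposition \ref{fibres}. The acyclicity lemma \cite{PS} says that such a complex is exact in positive degrees. By the local criterion for flatness, $\cK_z$ is then exact in positive degrees and $\sM_z$ is flat over $R_0$.

Since $E$ is exact, $E(\bA_\lambda)$ embeds in the top term of $\cK$ at $z$. An eigenvector for $(\theta_x,a_x)$ is a cycle there. So $\theta_x$ occurs in
\[
H_g(\cK\otimes k(z))=\operatorname{Tor}^R_g(\sM_z,k(z)).
\]
Hence the localisation of $\sM_z$ at $\ker\theta_x$ is non-zero, which gives the point $x$.

The point $z$ is isolated in its fibre in the support of $\sM$. By Weierstrass preparation, $\sM_z$ is killed, for each coordinate of $\widehat Y$ centred at $a_x$, by a Weierstrass polynomial in that coordinate over $R_0$. Choose $\cY$ small. Then choose $\cU$ so small that these polynomials are distinguished on $\cU\times\cY$. We obtain (1), and $\sM(\cU\times\cY)$ is finite over $\sO(\cU)$.

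As $R_0$ is henselian, shrinking $\cU$ separates $x$ from the other points above $(\lambda,0)$. This defines $\cV$. By flatness, a further shrinking gives (2). Finally, $\sO(\cV)$ is a subalgebra of $\End_{\sO(\cU)}(\sM(\cV))$. It is thus finite and torsion-free over $\sO(\cU)$, which gives (3).
\end{proof}

\section{The classical points and the ramification locus}

\subsection{The control theorem}

\begin{Theorem}[Control theorem]\label{control}
For every affinoid open $\cY\subset\widehat Y$ there is a constant $C\geq0$ with the following property. Let $(\lambda,u)\in\cW$, with $u$ integral and $u_\gamma\geq C$ for all $\gamma\in\Gamma$.
\begin{enumerate}
\item Over $\{(\lambda,u)\}\times\cY$, the complex $\cK$ is a resolution of $E(\bA_\lambda)[p^u\cY]$. This is compatible with $\TT$, and $U_y$ acts as $p^{\pr{u}{y}}a(y)$.
\item If moreover $\lambda$ is integral and $k_\beta-\pr{u}{w_\beta}\geq C$ for all $\beta\notin I^0$, then
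\[
E(\bA_\lambda)[p^u\cY]=E(V_\lambda)[p^u\cY].
\]
\end{enumerate}
\end{Theorem}
\begin{proof}
By \eqref{translate}, we may work at $(\lambda,0)$ with the character $a'=p^ua$. For each $y$, the valuation of $a(y)$ is bounded on $\cY$.

(1) Suppose that $\epsilon_\gamma=-$ for some $\gamma$. We have
\[
v_p(a'(y'_\gamma))=v_p(a(y'_\gamma))-u_\gamma .
\]
By Lemma \ref{pieces}(2), if $C$ is large then $|a'(y'_\gamma)|>\|U_{y'_\gamma}\|$ everywhere on $\cY$. So $U_{y'_\gamma}-a'(y'_\gamma)$ is invertible on $\cK^\epsilon$. It is also null-homotopic, so $\cK^\epsilon$ is acyclic. Hence $\cK^+\to\cK$ is a quasi-isomorphism, and we conclude by Proposition \ref{fibres}.

(2) The weight $\lambda$ is now dominant. For $\beta\notin I^0$, let $\bA^\beta\subset\bA_\lambda$ be the kernel of $\Theta_\beta^{k_\beta+1}$. It is closed and $J$-stable, and it contains the homogeneous components of its elements. These components are polynomials, so the intersection of the $\bA^\beta$ is $V_\lambda$. Intersecting them one at a time filters $\bA_\lambda/V_\lambda$ by pieces of the form
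\[
V=V'/(V'\cap\bA^\beta),
\]
where $V'$ is closed, $J$-stable and graded. It suffices to prove that the Koszul complex of each $E(V)$ is acyclic.

A polynomial of degree $\nu$ with $\pr{\nu}{w_\beta}\leq k_\beta$ is killed by $\Theta_\beta^{k_\beta+1}$, because $\nu-(k_\beta+1)\beta$ is not a sum of positive roots. Such components can be removed from a representative of a class in $V$ without increasing its norm. Thus $t_{w_\beta}$ has norm at most $|p|^{k_\beta+1}$ on $V$. Since $d(w_\beta)=0$, the same bound holds for $U_{w_\beta}$ on $E(V)$.

The operator $U_{w_\beta}$ acts on the Koszul homology as $a'(w_\beta)$. For $\beta\in\Delta'$ this is clear. For $\beta=\alpha_b$, the sum of the $y_\gamma$ with $\gamma$ in the span of $I_b$ equals $w_\beta$ plus a non-negative integer combination of the $w_{\beta'}$, $\beta'\in\Delta'$. So the claim follows from Proposition \ref{mult}, which also shows that $U_{w_\beta}$ commutes with the differential.

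If $C$ is large, then everywhere on $\cY$ we have
\[
v_p(a'(w_\beta))=v_p(a(w_\beta))+\pr{u}{w_\beta}<k_\beta+1 .
\]
So $U_{w_\beta}-a'(w_\beta)$ is invertible, and the homology vanishes.
\end{proof}

\subsection{The ramification locus}
Let $x$ be a classical eigensystem of weight $\lambda_0$. Take $\cU$, $\cY$, $\cV$ from Theorem \ref{local} and $C$ from Theorem \ref{control}. Call a point of $\cU$ a \emph{cone point} if it satisfies all the conditions of Theorem \ref{control}(2). We use the same name for the points of $\cV$ above it.

The functions $u_\gamma$ and $k_\beta-\pr{u}{w_\beta}$ $(\beta\notin I^0)$ form a system of coordinates on $\cW$. In any polydisc inside $\cU$ centred at an integral point, the cone points contain a product of infinite sets in these coordinates. They are therefore Zariski dense in it.

By Theorem \ref{finite} and Theorem \ref{control}, the fibre of $\sM(\cV)$ over a cone point $(\lambda,u)$ is a sum of eigenspaces in $E(V_\lambda)$. It has one eigenspace for each point $x'$ of $\cV$ above $(\lambda,u)$, namely that of $(\theta_{x'},p^ua_{x'})$. Let $m(x')$ be its dimension. Since $\sM(\cV)$ is a faithful $\sO(\cV)$-module, $m(x')\geq1$.

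The following argument with multiplicities goes back to G.~Chenevier \cite{Chenevier}.

\begin{Proposition}\label{ram}
The affinoid $\cV$ is reduced, and $\wt$ is \'etale outside a hypersurface of $\cU$. For a cone point $x'\in\cV$, the following are equivalent:
\begin{enumerate}
\item $\wt$ is unramified at $x'$;
\item $\wt$ is \'etale at $x'$;
\item $m(x'')=m(x')$ for all cone points $x''$ sufficiently close to $x'$.
\end{enumerate}
\end{Proposition}
\begin{proof}
The algebra $\sO(\cV)$ acts semisimply on the fibre of $\sM(\cV)$ over each cone point. A nilpotent element is thus a matrix over $\sO(\cU)$ vanishing on a Zariski dense set, so it is zero. A reduced finite torsion-free $\sO(\cU)$-algebra is generically \'etale, which gives the hypersurface.

Choose a polydisc $\cU'$ around $\wt(x')$ and a connected component $\cV'$ of its preimage in which $x'$ is the only point above $\wt(x')$. Then $\sM(\cV')$ has rank $m(x')$. Hence
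\begin{equation}\label{sum}
m(x')=\sum m(x''),
\end{equation}
the sum being over the geometric points of $\cV'$ above any given cone point of $\cU'$.

Assume (1). By Nakayama's lemma, the injection $\sO(\cU')\to\sO(\cV')$ is surjective after shrinking $\cU'$. This gives (2), and also (3) by \eqref{sum}. Clearly (2) implies (1).

Assume (3). After shrinking $\cU'$, \eqref{sum} shows that there is just one point above each cone point. By semisimplicity, every element of $\sO(\cV')$ acts as a scalar on a Zariski dense set of fibres of $\sM(\cV')$. It is therefore a scalar. So $\sO(\cV')=\sO(\cU')$, which gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{local} provides $\cU$, $\cV$, $\theta$, $a$ and part (1), and shows that $a$ has constant slope $h$. Every point of $\cV$ lies in the support of the corresponding fibre of $\sM(\cV)$. So Theorem \ref{control} gives part (2) and the classicality in part (3). Cone points are Zariski dense in $\cU$, and each irreducible component of $\cV$ is finite and surjective over $\cU$. So they are Zariski dense in $\cV$. Reducedness and part (4) are Proposition \ref{ram}.
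\end{proof}

\subsection{Some consequences}

\begin{Corollary}\label{cor}
Let $x$ be as in Theorem \ref{main}, with $I\neq\emptyset$, and let $n\geq1$.
\begin{enumerate}
\item Let $\lambda_1\in\Z^g$ and $u_1\in\Z\Gamma$ satisfy $u_{1,\gamma}>0$ for all $\gamma$, $\pr{\lambda_1}{\beta^\vee}=0$ for $\beta\in I^0$, and $\pr{\lambda_1}{\beta^\vee}>\pr{u_1}{w_\beta}$ for $\beta\notin I^0$. Then $x$ lies in a family, finite and surjective over a disc around $t=0$, whose members at all large $t\in(p-1)\Z$ in that disc are classical of weight $\lambda_0+t\lambda_1$ and slope $h+tu_1$.
\item There is an integer $D\geq1$ such that, for every $u\in D\Z\Gamma$ with all $u_\gamma\geq C$, some overconvergent eigensystem of weight $\lambda_0$ and slope $h+u$ is congruent to $x$ modulo $p^n$ on all of $\TT$.
\item Let $\lambda\in\lambda_0+D\Z^g$ have the same coordinates as $\lambda_0$ at $I^0$, and sufficiently large coordinates elsewhere. The number of automorphic representations contributing to $E(V_\lambda)$ and congruent to $x$ modulo $p^n$ on $\TT$ is $\gg_{x,n}\prod_{b=1}^sk_{\alpha_b}^{|I_b|}$.
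\end{enumerate}
\end{Corollary}
\begin{proof}
For (1), pull $\cV$ back along $t\mapsto(\lambda_0+t\lambda_1,tu_1)$.

Every $\tau\in\TT$ acts with norm at most $1$ on the terms of $\cK$, so $|\theta(\tau)|\leq1$ on $\cV$. Let $r$ be the rank of $\sM(\cV)$. The non-leading coefficients of the characteristic polynomial of $\tau-\theta_x(\tau)$ on $\sM(\cV)$ are bounded by $1$ on $\cU$ and vanish at its centre. They are therefore bounded by $|p|^{rn}$ on the concentric polydisc of relative radius $|p|^{rn}$. Above that polydisc, $\theta\equiv\theta_x\pmod{p^n}$ on all of $\TT$.

Choose $D$ divisible by $p-1$ and by a large power of $p$. Then (2) follows from Theorem \ref{main}(2). For (3), the number of $u\in D\Z\Gamma$ such that $(\lambda,u)$ is a cone point is $\gg\prod_bk_{\alpha_b}^{|I_b|}$. Each gives a classical eigensystem of slope $h+u$. In a fixed weight, the slope is determined by the local component at $p$, by the proof of Lemma \ref{roche}. So different $u$ give different representations.
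\end{proof}

We finish with the case in which all the slopes vary.

\begin{Corollary}\label{unitary}
Let $G$ be a definite unitary group over $\Q$ in $r\geq2$ variables with $G(\Q_p)\simeq\GL_r(\Q_p)$, where $p>r$, and fix a neat tame level. Then Theorem \ref{main} and Corollary \ref{cor} hold for $G$, with $g=r-1$, for every $\fm$ and every $I\subset\Delta$.

In particular, every classical eigensystem $x$ of deep nebentypus lies in an $r$-dimensional family in which the weight is $\lambda_0+(k,0,\dots,0)$ and all $r-1$ slopes vary independently. For each $n$ and all large $k\in D\Z$, a positive proportion of the eigenforms of that weight, bounded below independently of $k$, are congruent to $x$ modulo $p^n$.
\end{Corollary}
\begin{proof}
We keep the last entry of the weight fixed, so that the $k_\beta$ are again coordinates. Apart from the root datum, the proofs used Lemma \ref{roche}, the projectivity of $M$ and the semisimplicity of $E(V_\lambda)$. The proof of Lemma \ref{roche} applies to $\GL_r$. The locally symmetric spaces are finite sets, so (H) holds with $q=0$, and this gives the other two inputs. Every subset of $\Delta$ has components of type $A$. When $I=\Delta$ we have $\eta=0$ and $\Phi'=\emptyset$, and the arguments are unchanged.

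For the last assertion, take $I=\Delta$ and $\alpha_1=\beta_1$. Corollary \ref{cor}(3) gives $\gg k^{r-1}$ congruent eigenforms. By Weyl's dimension formula, the whole space has dimension $O(k^{r-1})$.
\end{proof}

\begin{thebibliography}{WXZ17}
\small
\bibitem[AIP15]{AIP} F.~Andreatta, A.~Iovita, V.~Pilloni, \emph{$p$-adic families of Siegel modular cuspforms}, Ann. of Math. 181 (2015), 623--697.
\bibitem[BGG75]{BGG} I.~N.~Bernstein, I.~M.~Gelfand, S.~I.~Gelfand, \emph{Differential operators on the base affine space and a study of $\mathfrak{g}$-modules}, in Lie groups and their representations, Halsted, 1975.
\bibitem[BK98]{BKu} C.~Bushnell, P.~Kutzko, \emph{Smooth representations of reductive $p$-adic groups: structure theory via types}, Proc. London Math. Soc. 77 (1998), 582--634.
\bibitem[BK05]{BKi} K.~Buzzard, L.~Kilford, \emph{The 2-adic eigencurve at the boundary of weight space}, Compos. Math. 141 (2005), 605--619.
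\bibitem[Che11]{Chenevier} G.~Chenevier, \emph{On the infinite fern of Galois representations of unitary type}, Ann. Sci. \'ENS 44 (2011), 963--1019.
\bibitem[CM98]{CM} R.~Coleman, B.~Mazur, \emph{The eigencurve}, in Galois representations in arithmetic algebraic geometry, Cambridge University Press, 1998.
\bibitem[Con24]{Conti} A.~Conti, \emph{$p$-adic rigidity of eigenforms of infinite slope}, arXiv:2403.16918.
\bibitem[CS04]{CS} R.~Coleman, W.~Stein, \emph{Approximation of eigenforms of infinite slope by eigenforms of finite slope}, in Geometric aspects of Dwork theory, de Gruyter, 2004.
\bibitem[GM98]{GM} F.~Gouv\^ea, B.~Mazur, \emph{On the density of modular representations}, in Computational perspectives on number theory, AMS, 1998.
\bibitem[GN22]{GN} T.~Gee, J.~Newton, \emph{Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu 21 (2022); arXiv:1609.06965.
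\bibitem[Han17]{Hansen} D.~Hansen, \emph{Universal eigenvarieties, trianguline Galois representations, and $p$-adic Langlands functoriality}, J. reine angew. Math. 730 (2017), 1--64.
\bibitem[JN19]{JN} C.~Johansson, J.~Newton, \emph{Extended eigenvarieties for overconvergent cohomology}, Algebra Number Theory 13 (2019), 93--158.
\bibitem[Kie67]{Kiehl} R.~Kiehl, \emph{Der Endlichkeitssatz f\"ur eigentliche Abbildungen in der nichtarchimedischen Funktionentheorie}, Invent. Math. 2 (1967), 191--214.
\bibitem[KL16]{KL} K.~Kedlaya, R.~Liu, \emph{Finiteness of cohomology of local systems on rigid analytic spaces}, preprint, 2016.
\bibitem[KS12]{KS} J.~Kohlhaase, B.~Schraen, \emph{Homological vanishing theorems for locally analytic representations}, Math. Ann. 353 (2012), 219--258.
\bibitem[Loe11]{Loeffler} D.~Loeffler, \emph{Overconvergent algebraic automorphic forms}, Proc. London Math. Soc. 102 (2011), 193--228.
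\bibitem[LWX17]{LWX} R.~Liu, D.~Wan, L.~Xiao, \emph{The eigencurve over the boundary of weight space}, Duke Math. J. 166 (2017), 1739--1787.
\bibitem[Mat00]{Mathieu} O.~Mathieu, \emph{Classification of irreducible weight modules}, Ann. Inst. Fourier 50 (2000), 537--592.
\bibitem[PS73]{PS} C.~Peskine, L.~Szpiro, \emph{Dimension projective finie et cohomologie locale}, Publ. Math. IH\'ES 42 (1973), 47--119.
\bibitem[Roc98]{Roche} A.~Roche, \emph{Types and Hecke algebras for principal series representations of split reductive $p$-adic groups}, Ann. Sci. \'ENS 31 (1998), 361--413.
\bibitem[RZ20]{RZ} R.~Ren, B.~Zhao, \emph{Spectral halo for Hilbert modular forms}, arXiv:2005.14267.
\bibitem[Urb11]{Urban} E.~Urban, \emph{Eigenvarieties for reductive groups}, Ann. of Math. 174 (2011), 1685--1784.
\bibitem[Wu20]{Wu} J.-F.~Wu, \emph{A pairing on the cuspidal eigenvariety for $\mathrm{GSp}_{2g}$ and the ramification locus}, arXiv preprint, 2020.
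\bibitem[WXZ17]{WXZ} D.~Wan, L.~Xiao, J.~Zhang, \emph{Slopes of eigencurves over boundary disks}, Math. Ann. 369 (2017); arXiv:1407.0279.
\bibitem[Ye20]{Ye} L.~Ye, \emph{Slopes in eigenvarieties for definite unitary groups}, arXiv:2004.12490.
\bibitem[YZ25]{YZ} X.~Yang, X.~Zhu, \emph{On the generic part of the cohomology of Shimura varieties of abelian type}, arXiv:2505.04329.
\end{thebibliography}

\end{document}
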